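\documentclass[a4paper,UKenglish]{lipics-v2021}
\hideLIPIcs
\nolinenumbers
\newcommand{\tl}{\triangleleft}
\newcommand{\tle}{\trianglelefteq}
\newcommand{\tr}{\triangleright}
\newcommand{\tre}{\trianglerighteq}
\newcommand{\val}{\operatorname{val}}

\title{The worst-case complexity of random strategy improvement}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc{Theory of computation~Logic and verification}
\keywords{Parity game, Strategy improvement, Random-Edge, Symmetric strategy improvement, Worst-case complexity}

\begin{document}
\maketitle

\begin{abstract}
Random-Edge is the simplest randomized form of strategy improvement for parity games: in every iteration it makes one improving move, chosen uniformly at random. By work of Friedmann, Hansen and Zwick (STOC 2011) it can take $2^{\Omega(n^{1/4})}$ iterations on games with $n$ nodes, while the known upper bounds were exponential.

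We prove that its worst-case expected number of iterations is $n^{\Theta(\sqrt n)}$. In particular, Random-Edge is subexponential on parity games. The upper bound only requires that every improving move has some chance of being made. Hence an inverse polynomial amount of noise makes every improvement rule subexponential, and the same is true for symmetric strategy improvement. We also obtain a subexponential bound for the rule Switch-Half.
\end{abstract}

\section{Introduction}
We study strategy improvement for parity games, which are infinite turn-based games of two players on a directed graph. The algorithm evaluates a strategy by a \emph{valuation} of the nodes and makes improving moves until none is left. An \emph{improvement rule} decides which moves to make.

The number of iterations is of interest for two reasons. First, solving parity games is equivalent to model checking for the modal $\mu$-calculus~\cite{EJS}, and strategy improvement is one of the standard methods for it. Second, improvement rules correspond closely to pivot rules of the simplex method~\cite{Maat}, and several lower bounds for pivot rules were first found as parity games~\cite{Friedmann}.

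\subparagraph{Related work}
Parity games were shown to be solvable in quasi-polynomial time in~\cite{Calude}. Polynomial algorithms of high degree, based on a search procedure by OpenAI, appeared in 2026, see~\cite{Comin}. These results do not bound the number of iterations of the classical improvement rules.

Discrete strategy improvement is due to V\"oge and Jurdzi\'nski~\cite{VJ}. Superpolynomial lower bounds are known for the common deterministic rules~\cite{Friedmann} and for whole classes of rules~\cite{DLMM}. Schewe, Trivedi and Varghese~\cite{STV} proposed symmetric strategy improvement (SSI) to escape such examples. Van Dijk, Loho and Maat~\cite{DLM} showed that SSI and a generalization of it are exponential for every improvement rule, because the opponent's strategy hides the important moves. They asked whether the two strategies can interact in some way that avoids an exponential worst case.

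The other classical way to escape is randomization. The recursive rule Random-Facet~\cite{Kalai,MSW} leads to a bound of $2^{O(\sqrt{n\log n})}$ for games with $n$ nodes~\cite{BSV}. Much less was known about the two basic memoryless rules. \emph{Random-Edge} makes one uniformly random improving move, and \emph{Switch-Half}~\cite{MS} switches every improvable node with probability $1/2$. Friedmann, Hansen and Zwick~\cite{FHZ,Friedmann} proved a lower bound of $2^{\Omega(n^{1/4})}$ for Random-Edge. Acyclic unique sink orientations of the $n$-cube are an abstract model of games with binary choices. In that model Random-Edge can take $2^{\Omega(\sqrt{n\log n})}$ steps~\cite{MSz,HZ}, and upper bounds for the two rules are $O(1.80^n)$ and $O(1.5^n)$~\cite{HPZ}. To our knowledge, no subexponential upper bound on parity games was known for either rule.

\subparagraph{Our contribution}
We determine the worst-case complexity of Random-Edge up to a constant factor in the exponent. As in~\cite{DLM}, we work with sink parity games, to which every parity game reduces with a linear number of nodes.

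\begin{theorem}\label{thm:main}
Consider a sink parity game with $n$ nodes, $n_0$ of which belong to player~0. From every admissible strategy, the expected number of iterations of Random-Edge is at most $n^{7\sqrt{n_0}+7}$.

Conversely, fix $\delta>0$. For every large $n$, there are a sink parity game with $n$ nodes and at most $n^{1+\delta}$ edges, and an admissible strategy, from which Random-Edge takes $n^{\Omega(\sqrt n)}$ iterations with probability $1-o(1)$.
\end{theorem}

The upper bound is our main result. It survives arbitrary improving moves between the random ones, and it extends to rules that switch many nodes at once.

\begin{theorem}\label{thm:noise}
On sink parity games with $n$ nodes, the expected number of iterations is
\begin{enumerate}
\item $2^{O((n\log n)^{2/3})}$ for Switch-Half;
\item $(n/\eta)^{O(\sqrt n)}$ for strategy improvement, SSI and generalized SSI with \emph{any} improvement rule, if each iteration is replaced independently with probability $\eta>0$ by one uniformly random improving move.
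\end{enumerate}
\end{theorem}

So no exponential parity game example, for any rule, withstands noise of rate $1/\mathrm{poly}(n)$.

\subparagraph{Technical overview}
For the upper bound, we ignore all priorities below some threshold and consider the edges that are tight for the resulting truncated valuation. If player 0 has a dominion of size at most $s$ among these edges, then Random-Edge improves the truncated valuation within $s$ iterations with probability $n^{-O(s)}$. Separating small from large dominions is the idea behind the algorithm of Jurdzi\'nski, Paterson and Zwick~\cite{JPZ}, and dominions inside strategy improvement appear as the snares of Fearnley~\cite{Fearnley}.

The new ingredient deals with truncated valuations that have neither a small dominion nor a directly improving edge. We show that a run meets only $n^{O(n/s)}$ of them. Such a valuation has at most $n/s$ large level sets. Within one run, it is determined by $O(\log n)$ bits per large level set, even though these bits do not say which nodes the sets contain.

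For the lower bound, we build a counter with $\Theta(\sqrt n)$ digits in base $n^{\Omega(1)}$. From~\cite{Friedmann,FHZ} we take the use of slowly closing cycles, delay chains and duplicated edges. In our game, a single ring of $O(\sqrt n)$ nodes stores a whole digit, and it advances too early only with probability $n^{-\Omega(\sqrt n)}$.

\subparagraph{Paper organization}
Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:fair} introduces the class of rules covered by the upper bound, which is proved in Section~\ref{sec:count}. Section~\ref{sec:example} presents the matching example. Section~\ref{sec:conclude} derives the two theorems, and we end with a discussion.

\section{Preliminaries}\label{sec:prelim}
\subparagraph{Parity games}
A parity game consists of a directed graph $G=(V,E)$ without parallel edges in which every node has a successor, a partition $V=V_0\cup V_1$, and an integer priority for every node. Player $i$ chooses the successor at nodes of $V_i$. Player 0 wins an infinite play if the largest priority that occurs infinitely often is even. We write $n=|V|\ge2$ and $n_0=|V_0|$.

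A cycle is \emph{even} or \emph{odd} according to its largest priority. A strategy $\sigma$ of player 0 picks a successor $\sigma(v)$ for each $v\in V_0$. The graph $G_\sigma$ consists of these edges and all edges of player~1. Strategies of player 1 are defined likewise.

\subparagraph{Sink parity games}
Suppose that there is a node $\top$, the \emph{sink}, whose priority is smaller than all others and whose only outgoing edge is a loop. A strategy $\sigma$ of player 0 is \emph{admissible} if all other cycles of $G_\sigma$ are even. For player 1, they must be odd. The game is a \emph{sink parity game} if both players have an admissible strategy.

A parity game in which no cycle belongs to a single player can be solved by optimizing in a sink parity game with two more nodes~\cite[Section~2]{DLM}. The condition on cycles is met after putting, in front of each node, a new node of the other player with a low priority.

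\subparagraph{Valuations of strategies}
Number the priorities occurring outside $\top$ in increasing order by \emph{ranks} $1,\dots,d$. For $v\ne\top$, let $[v]\in\mathbb Z^d$ be the unit vector of the rank of $v$. For distinct $x,y\in\mathbb Z^d$, consider the highest rank $j$ at which they differ. We write $x\tl y$ if the priority of rank $j$ is even and $x_j<y_j$, or if it is odd and $x_j>y_j$. This total order is compatible with addition. A cycle is even exactly if the sum of $[v]$ over its nodes is $\tr 0$.

For admissible $\sigma$, the \emph{valuation} $\Xi_\sigma(v)$ is the least sum of these vectors along a path from $v$ to $\top$ in $G_\sigma$. It is attained by a simple path, so its entries lie in $\{0,\dots,n-1\}$. We have $\Xi_\sigma(\top)=0$ and
\begin{equation}\label{eq:bellman}
\Xi_\sigma(v)=[v]+\min\{\Xi_\sigma(u):(v,u)\text{ is an edge of }G_\sigma\}\qquad(v\neq\top).
\end{equation}

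\subparagraph{Strategy improvement}
An edge $(v,u)$ with $v\in V_0$ is an \emph{improving move} if $\Xi_\sigma(u)\tr\Xi_\sigma(\sigma(v))$. We use the following standard facts.

\begin{lemma}[{\cite{VJ}, see also \cite[Section~2]{DLM}}]\label{lem:mono}
If $\sigma'$ arises from an admissible strategy $\sigma$ by improving moves, at most one per node, then $\sigma'$ is admissible and $\Xi_\sigma(v)\tle\Xi_{\sigma'}(v)$ for all $v$. An admissible strategy without improving moves is optimal, that is, its valuation is pointwise maximal.
\end{lemma}

Random-Edge chooses uniformly among all improving moves. Switch-Half selects each node that has an improving move independently with probability $1/2$, and makes a uniformly random improving move at each selected node.

\subparagraph{Symmetric strategy improvement}
Valuations and improving moves of player 1 are defined symmetrically. SSI and generalized SSI maintain an admissible strategy for each player, and stop when both are optimal. We only need that each of their iterations makes some improving moves for the two players. The random move in Theorem~\ref{thm:noise} is drawn from all improving moves of both players, including those that SSI would filter out.

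\section{Generalized random strategy improvement}\label{sec:fair}
A \emph{run} is a random sequence $\sigma_0,\sigma_1,\dots$ of admissible strategies in which each strategy arises from the previous one by a possibly empty set of improving moves. The choice may depend on the history and on other data, such as a strategy of player 1.

\begin{definition}
Let $s\ge1$ be an integer. A run is \emph{$(s,\varepsilon)$-fair} if the following holds in every iteration, conditioned on any history. For every $W\subseteq V_0$ with $|W|\le s$ and every improving move $e$ starting in $W$, with probability at least $\varepsilon$ the iteration makes the move $e$ and no other move starting in $W$.
\end{definition}

Nothing is required of the moves outside $W$. This section and the next prove the following bound.

\begin{proposition}\label{prop:upper}
An $(s,\varepsilon)$-fair run reaches an optimal strategy after at most $s\,\varepsilon^{-s}\,n^{5n_0/s+4}$ iterations in expectation.
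\end{proposition}

\subparagraph{Truncated valuations}
For $x\in\mathbb Z^d$ and $1\le r\le d+1$, let $x^r$ be $x$ with the entries of rank below $r$ set to zero. Truncation is additive and preserves $\tle$. Hence~\eqref{eq:bellman} holds for the truncated valuation $\Xi^r_\sigma$ with $[v]^r$ in place of $[v]$. Moreover, $\Xi_\sigma^r$ never decreases during a run, so it never returns to a function that it has left.

\begin{definition}\label{def:stable}
Let $\xi=\Xi^r_\sigma$. An edge $(v,u)$ with $v\ne\top$ is \emph{tight} if $\xi(v)=[v]^r+\xi(u)$.

A \emph{tight dominion} is a nonempty set $W\subseteq V\setminus\{\top\}$, with a choice $\chi$ of one tight outgoing edge at each node of $W\cap V_0$, that has the following property. The edges of $\chi$ and the tight edges starting in $W\cap V_1$ all end in $W$, and they form only even cycles.

We call $\xi$ \emph{stable} if
\begin{enumerate}
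\item $\xi(v)\tre[v]^r+\xi(u)$ for every edge $(v,u)$ with $v\in V_0\setminus\{\top\}$, and
\item every tight dominion contains more than $s$ nodes of player 0.
\end{enumerate}
\end{definition}

These notions depend only on $r$ and the function $\xi$, and not on the strategy that gave rise to $\xi$. This is why other moves cannot interfere in the next lemma.

\begin{lemma}\label{lem:progress}
Suppose that $\xi=\Xi^r_{\sigma_t}$ is not stable in an $(s,\varepsilon)$-fair run. Then $\Xi^r_{\sigma_{t+s}}\ne\xi$ with conditional probability at least $\varepsilon^s$.
\end{lemma}
\begin{proof}
An edge $(v,u)$ that violates the first condition is an improving move. By~\eqref{eq:bellman} and Lemma~\ref{lem:mono}, making it increases the truncated valuation of $v$.

Otherwise there is a tight dominion $(W,\chi)$ with $|W\cap V_0|\le s$. We claim that every admissible $\sigma$ with $\Xi^r_\sigma=\xi$ has an improving move in $\chi$. Suppose not. Starting in $W$, follow $\chi$ at nodes of player 0, and an edge attaining the minimum in~\eqref{eq:bellman} at nodes of player~1. The latter edges are tight, so we stay in $W$ and close an even cycle. But every edge $(v,u)$ that we follow satisfies $\Xi_\sigma(v)\tre[v]+\Xi_\sigma(u)$. Hence the sum of $[v]$ over the cycle is $\tle0$, a contradiction.

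So while the truncated valuation equals $\xi$, each iteration has probability at least $\varepsilon$ of making a move from $\chi$ and no other move in $W$. Such an iteration increases the number of nodes at which the strategy agrees with $\chi$. By the claim, the truncated valuation must have changed by the time the agreement is complete. This takes at most $s$ such iterations in a row.
\end{proof}

\section{Counting stable valuations}\label{sec:count}
We first compare a stable valuation with a later one. Given two admissible strategies $\sigma$ and $\sigma'$, a \emph{$j$-cell} is a maximal set of nodes on which both $\Xi^j_\sigma$ and $\Xi^j_{\sigma'}$ are constant. Every $(j+1)$-cell is a union of $j$-cells. We call a node \emph{$j$-high} if it is $\top$ or has rank at least $j$.

\begin{lemma}\label{lem:cells}
Suppose that $\Xi^r_\sigma$ is stable, that $\Xi_\sigma\tle\Xi_{\sigma'}$ pointwise, and that $\Xi^r_\sigma\ne\Xi^r_{\sigma'}$. Let $h\ge r$ be the highest rank at which the two valuations differ at some node. Then there are sets $W_h\supseteq W_{h-1}\supseteq\dots\supseteq W_r$ such that each $W_j$ is a $j$-cell without $j$-high nodes, and $|W_r\cap V_0|>s$.
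\end{lemma}
\begin{proof}
For $r\le j\le h$, put $\Delta^j=\Xi^j_{\sigma'}-\Xi^j_\sigma$. Let $E_j$ consist of the edges of $\sigma'$ and the edges of player 1 that are tight for $\Xi^j_\sigma$, leaving out the loop at $\top$. Every node other than $\top$ has an outgoing edge in $E_j$, and $E_r\subseteq\dots\subseteq E_h$. Each $(v,u)\in E_j$ satisfies
\begin{equation}\label{eq:two}
\Xi^j_\sigma(v)\tre[v]^j+\Xi^j_\sigma(u)\qquad\text{and}\qquad\Xi^j_{\sigma'}(v)\tle[v]^j+\Xi^j_{\sigma'}(u).
\end{equation}
The first inequality follows from stability if $v\in V_0$ and from tightness if $v\in V_1$. The second holds because the edge lies in $G_{\sigma'}$. Therefore $\Delta^j(u)\tre\Delta^j(v)$, and equality forces equality in both parts of~\eqref{eq:two}.

Let $W_{h+1}$ be the set of nodes at which $\Delta^h$ is maximal. The maximum is $\tr0$, so $\top\notin W_{h+1}$. This set is a union of $h$-cells, and no edge of $E_h$ leaves it.

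Now let $r\le j\le h$, and suppose that $W_{j+1}$ is a nonempty union of $j$-cells that no edge of $E_j$ leaves. Let $U$ consist of the nodes that maximize $\Delta^j$ within $W_{j+1}$. Among the $j$-cells in $U$, let $W_j$ be one for which the sum of the entries of $\Xi^j_\sigma$ is smallest.

Take an edge $(v,u)\in E_j$ with $v\in W_j$. Then $u\in U$, and both parts of~\eqref{eq:two} are equalities. In particular $\Xi^j_\sigma(u)=\Xi^j_\sigma(v)-[v]^j$, so the choice of $W_j$ gives $[v]^j=0$. Thus $v$ is not $j$-high, and $u$ lies in the same $j$-cell as $v$. So no edge of $E_j$ leaves $W_j$, and the construction continues.

Finally, $W_r$ with the edges of $\sigma'$ is a tight dominion for $\Xi^r_\sigma$. Indeed, we just saw that the edges of $E_r$ starting in $W_r$ are tight and end in $W_r$. Their cycles are even because $\sigma'$ is admissible. Stability gives $|W_r\cap V_0|>s$.
\end{proof}

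For a single strategy the situation is the opposite: \emph{every} level set of $\Xi^j_\sigma$ contains a $j$-high node. To find one, start in the level set and follow an optimal path of player 1 up to its first $j$-high node. Fix an ordering of $V$, and call the first $j$-high node of a level set its \emph{anchor}. By Lemma~\ref{lem:cells}, progress from a stable valuation makes many nodes change their anchor together. We show that a short description detects this.

\begin{definition}
Let $z_1,\dots,z_\kappa$ be the anchors of those level sets of $\Xi^r_\sigma$ that contain more than $s$ nodes of player 0, ordered so that $\Xi^r_\sigma(z_1)\tl\dots\tl\Xi^r_\sigma(z_\kappa)$. The \emph{signature} of $\Xi_\sigma^r$ consists of this list and, for each $i<\kappa$, of
\begin{itemize}
\item the highest rank $j_i\ge r$ at which $\Xi_\sigma(z_i)$ and $\Xi_\sigma(z_{i+1})$ differ,
\item the anchor $y_i$ of the level set of $\Xi^{j_i+1}_\sigma$ that contains $z_i$ and $z_{i+1}$, and
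\item the number $\sum_{v\in V}(\Xi_\sigma(v))_{j_i}$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:count}
For each $r$, at most $n^{5n_0/s+1}$ different stable functions $\Xi^r_\sigma$ occur in a run.
\end{lemma}
\begin{proof}
We have $\kappa\le n_0/s$. There are at most $n$ choices for each of $z_i$, $j_i$ and $y_i$, and at most $n^2$ for each sum. So there are at most $n^{5n_0/s+1}$ signatures.

Suppose that $\sigma$ precedes $\sigma'$ in the run, and that $\Xi^r_\sigma\ne\Xi^r_{\sigma'}$ are stable and have the same signature. Take $h$ and $W_h\supseteq\dots\supseteq W_r$ from Lemma~\ref{lem:cells}, and let $w\in W_r$. Both truncated valuations are constant on $W_r$, and $|W_r\cap V_0|>s$. Hence there are indices $a,b$ with
\begin{equation}\label{eq:anchors}
\Xi^r_\sigma(w)=\Xi^r_\sigma(z_a)\qquad\text{and}\qquad\Xi^r_{\sigma'}(w)=\Xi^r_{\sigma'}(z_b).
\end{equation}
If $a=b$, then the $r$-high node $z_a$ lies in $W_r$, which is impossible.

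So $a\ne b$. Choose $i$ with $\min(a,b)\le i<\max(a,b)$ such that $j=j_i$ is maximal. The list is sorted lexicographically for both strategies. Therefore, for each of them, the valuations of $z_a$, $z_b$ and $y_i$ agree above rank $j$, while those of $z_a$ and $z_b$ differ at rank $j$. Each of the following three cases is contradictory.

\emph{Case $j<h$.} By~\eqref{eq:anchors}, the nodes $y_i$ and $w$ lie in the same $(j+1)$-cell, which is $W_{j+1}$. But $y_i$ is $(j+1)$-high.

\emph{Case $j>h$.} Then $\Xi^j_\sigma=\Xi^j_{\sigma'}$, and~\eqref{eq:anchors} gives $\Xi^j_\sigma(z_a)=\Xi^j_\sigma(w)=\Xi^j_\sigma(z_b)$. But $z_a$ and $z_b$ differ at rank $j$.

\emph{Case $j=h$.} The two valuations agree above rank $h$, and $\Xi_\sigma\tle\Xi_{\sigma'}$. So all entries of rank $h$ that change do so in the same direction, and at least one changes. But their sum is part of the signature.
\end{proof}

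\begin{proof}[Proof of Proposition~\ref{prop:upper}]
If $\sigma$ is not optimal, then it has an improving move, so $\Xi^1_\sigma$ is not stable. Let $r\le d$ be maximal such that $\Xi^r_\sigma$ is not stable, and call $(r,\Xi^r_\sigma)$ the \emph{state} of $\sigma$.

We count the states in a run. The function $\Xi^{r+1}_\sigma$ is stable, or it is zero because $r=d$. By Lemma~\ref{lem:count} there are at most $n^{5n_0/s+1}$ possibilities for it. While it stays fixed, each change of $\Xi^r_\sigma$ moves the sum of all entries of rank $r$ in the same direction, so $\Xi^r_\sigma$ takes at most $n^2$ values. Summing over $r$, a run contains at most $n^{5n_0/s+4}$ states.

Divide the run into blocks of $s$ iterations. By Lemma~\ref{lem:progress}, a block that starts at a non-optimal strategy leaves its initial state forever with conditional probability at least $\varepsilon^s$. So the expected number of such blocks is at most $\varepsilon^{-s}n^{5n_0/s+4}$.
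\end{proof}

\section{Example for worst-case complexity}\label{sec:example}
Fix an integer $C\ge12$. We define a game $\mathcal G_Q$ for every large even integer $Q$, using the parameters
\[
k=Q^C,\qquad \Gamma=k/Q,\qquad R=Q^5,\qquad M=Q^6,\qquad \ell=Qk,\qquad \theta=\ell/R=k/Q^4 .
\]
The game is listed in Table~\ref{tab:game}. It has three parts.
\begin{itemize}
\item The \emph{counter} has $k$ digits. Each digit takes values $u\in\{-1,0,\dots,Q\}$, called \emph{slots}. Digit $i$ has two \emph{pointers} $f_i^0$ and $f_i^1$.
\item The \emph{clock} consists of two chains $t^c_1,\dots,t^c_{M\ell}$ for $c\in\{0,1\}$, and two nodes $r^0,r^1$ that repeatedly overtake each other.
\item Each digit has a \emph{ring} with $k$ nodes of player 0, its \emph{members}, in $\Gamma$ groups of size $Q$. A member of group $g$ chooses a \emph{hub} $h_{i,g,a}$. Here the \emph{type} $a=(u,\varphi)$ consists of a slot $u$ and a phase $\varphi\in\{0,1\}$. We then say that the member has type $a$ and slot $u$. From a hub, player 1 can continue around the ring or take the \emph{exit} $x_{i,a}$.
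\end{itemize}

\begin{table}[t]
\centering
\begin{tabular}{c|c|l}
Node & Player & Successors (nonzero weights in brackets)\\ \hline
$f_i^c$ & 0 & $e_{i,u}$ for all $u\equiv c \pmod 2$; all fast\\
$e_{i,u}$ & 1 & $z_{i,u}$, and if $u\ge1$ also $o_{i,\Gamma}$ $(-P_{i,u})$\\
$z_{i,u}$ & 1 & $f^0_{i+1}$ $(-L_{i,u})$ if $u\ge0$, and $f^1_{i+1}$ if $u=-1$\\
$f^0_{k+1}$ & 1 & $\top$\\
$f^1_{k+1}$ & 1 & $\top$ $(-\omega_{k+1})$\\ \hline
$t^c_j$ & 0 & \emph{forward} edge to $t^c_{j-1}$ $(-\lambda)$, \emph{reset} edge to $f_1^{1-c}$ $(-H)$; both fast\\
$r^\varphi$ & 0 & $t^c_{m\ell}$ $(+K_m)$ for both $c$ and all $m\equiv\varphi\pmod2$; all fast\\ \hline
$o_{i,0}$ & 1 & $o_{i,\Gamma}$ $(+\gamma)$\\
$o_{i,g}$ & 1 & the $Q$ members of group $g$ of ring $i$\\
such a member & 0 & $h_{i,g,a}$ for all types $a$\\
$h_{i,g,a}$ & 1 & $x_{i,a}$ $(-\lambda_u)$, $o_{i,g-1}$ $(-\lambda_u)$\\
$x_{i,a}$ & 1 & $y_{i,a}$ $(+B_{i,u})$\\
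$y_{i,a}$ & 1 & $r^\varphi$, $z_{i,u}$ $(+D_u)$
\end{tabular}
\caption{Nodes and edges of $\mathcal G_Q$. Here $1\le i\le k$, $1\le g\le\Gamma$, $1\le j\le M\ell$, $1\le m\le M$ and $a=(u,\varphi)$. The node $t^c_0$ is $f_1^c$.}
\label{tab:game}
\end{table}

\smallskip
\textit{Weights.} The weights come from the ordered list of positive constants
\[
\lambda_{-1}\ll\lambda_0\ll\dots\ll\lambda_Q\ll\gamma\ll K_1\ll\dots\ll K_M\ll H\ll(\text{block }1)\ll\dots\ll(\text{block }k)\ll\omega_{k+1},
\]
where block $i$ is
\[
\omega_i\ll L_{i,Q-1}\ll\dots\ll L_{i,0}\ll B_{i,0}\ll P_{i,1}\ll B_{i,1}\ll\dots\ll P_{i,Q}\ll B_{i,Q}.
\]
We put $\lambda=\lambda_Q$ and $L_{i,-1}=L_{i,Q}=B_{i,-1}=0$. Further, $D_u=K_{M/2}$ for $0\le u<Q$, and $D_{-1}=D_Q=K_M$. The constants $\omega_1,\dots,\omega_k$ only serve the analysis.

\smallskip
\textit{Priorities.} No constant occurs with both signs. Give the constants increasing priorities above $2$, even for sign $+$ and odd otherwise. We subdivide each edge of nonzero weight by a node with the corresponding priority. A \emph{fast} edge is replaced by $R$ parallel paths of length two, each with its own subdividing node. These paths always have equal valuations, so switching between them is never improving. The sink has priority $1$, and all remaining nodes have priority $2$. The resulting game has $N=\Theta(k^2)$ nodes, because $M\ell R=Q^{12}k\le k^2$. It has $O(Qk^2)$ edges.

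For calculations, let the $j$-th constant in the list be $N^{3j}$. Let $\val(v)$ be the total weight of an optimal path of player 1 from $v$ to $\top$. The \emph{value} of an edge is its weight plus the value of its head. The order of values is the order of valuations with priority $2$ ignored. Hence values never decrease. An edge of player 0 is improving if its value exceeds that of the current edge, and it is not improving if its value is smaller.

\smallskip
\textit{Initial strategy.} In $\sigma_0$, the pointers $f_i^0$ and $f_i^1$ choose $e_{i,0}$ and $e_{i,-1}$, respectively. All chain nodes use their reset edges, all members have type $(0,0)$, and $r^0,r^1$ are arbitrary.

\smallskip
\textit{$\mathcal G_Q$ is a sink parity game.} Under $\sigma_0$, each cycle outside $\top$ goes around a ring and is dominated by $\gamma$. So $\sigma_0$ is admissible. If player 1 takes the exit at all hubs, and moves to $z_{i,u}$ at all nodes $e_{i,u}$ and $y_{i,a}$, then there is no cycle outside $\top$.

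\begin{proposition}\label{lem:lower}
Started from $\sigma_0$, Random-Edge takes $Q^{\Omega(k)}$ iterations on $\mathcal G_Q$ with probability $1-Q^{-\Omega(k)}$.
\end{proposition}

The idea is as follows. A digit can only advance when all members of its ring have moved to a higher slot. As long as the two exits of the current slot keep overtaking each other, such members are lured back. The edge of weight $D_u$ is a deadline at which these exits stop rising.

We start with two observations that hold for every admissible strategy. A move of a member is an \emph{up-move} if it does not decrease the slot. When a single ring is considered, we drop the index $i$ from its nodes.

\begin{observation}\label{obs:ring}
The following hold in each ring.
\begin{enumerate}
\item If some member has type $a$, then $\val(o_\Gamma)<\val(x_a)$, and $\val(o_g)<\val(x_a)+\gamma$ for $0\le g\le\Gamma$.
\item If $\val(x_a)\ge\mu$ for all types $a$ in use, then $o_\Gamma$ and all members have value at least $\mu-N\lambda$.
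\item At most $O(Q^3)$ up-moves are improving.
\end{enumerate}
\end{observation}
\begin{claimproof}
Every hub of group $g$ has an edge of negative weight to $o_{g-1}$. Therefore
\[
\val(o_0)>\val(o_1)>\dots>\val(o_\Gamma)=\val(o_0)-\gamma .
\]
A member of type $a$ in group $g$ gives $\val(o_g)<\val(x_a)$, which proves the first statement. For the second, note that an optimal path is simple and stays in the ring until it takes the exit of a type in use.

For the third, consider a member of type $a$ in group $g$. If $\val(x_a)>\val(o_{g-1})$, then the optimal path from its hub continues through $o_{g-1}$. Each hub of this group with the same or a higher slot offers player 1 the same continuation, with the same or a higher odd priority on the way. Its valuation is therefore not larger, even when priority $2$ is counted. So an improving up-move requires $\val(x_a)\le\val(o_{g-1})$. By the above, this can only hold in the first group that uses type $a$. There are $2Q+4$ types, so at most $(2Q+4)^2Q$ up-moves are improving.
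\end{claimproof}

A \emph{configuration} is a vector of slots $(u_1,\dots,u_k)$ in which $u_i=-1$ holds exactly if $u_{i+1}$ is odd, where $u_{k+1}=0$. Digit $i$ is \emph{active} if $u_i\ge0$. We put $F_i=-\sum_{j=i}^kL_{j,u_j}$, so $F_1\le\dots\le F_{k+1}=0$. Superscripts of $f$, $t$ and $r$ are read modulo $2$.

The \emph{critical} digit $i^*$ is the smallest $i$ with $u_i\notin\{-1,Q\}$. It satisfies $F_{i^*}=F_1$. The next configuration is obtained by increasing $u_{i^*}$ by one and changing all lower digits from $Q$ to $-1$, or from $-1$ to $0$. In particular, the parity of $u_1$ changes. Starting from $(0,\dots,0)$, this enumerates all configurations lexicographically up to $(Q,\dots,Q)$. There are more than $(Q/2)^k$ of them.

\begin{observation}\label{obs:bound}
Fix a configuration, and suppose that each active digit $i$ has a member with slot at most $u_i$. Then $\val(f_i^{u_i})\le F_i$ and $\val(f_i^{u_i+1})\le F_i-\omega_i$ for all $i\le k+1$.
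\end{observation}
\begin{claimproof}
Let $\mu_i$ be the larger value of the two pointers of digit $i$. From the table, $\mu_1\le\dots\le\mu_{k+1}$ and $\val(r^\varphi)\le\mu_1+K_M$. We use downward induction, where the case $i=k+1$ is clear. The induction hypothesis gives $\val(e_{i,u_i})\le F_i$. It remains to show $\val(e_{i,v})\le F_i-\omega_i$ for $v\ne u_i$.

If exactly one of $v$ and $u_i$ equals $-1$, then $\val(e_{i,v})\le F_{i+1}-\omega_{i+1}$. If $0\le v<u_i$, then $\val(e_{i,v})\le F_{i+1}-L_{i,v}$. Both bounds are at most $F_i-\omega_i$. Finally, if $v>u_i\ge0$, then Observation~\ref{obs:ring} gives
\[
\val(e_{i,v})\le\val(o_{i,\Gamma})-P_{i,v}\le B_{i,u_i}+\mu_1+K_M-P_{i,v}\le\mu_i-\omega_i .
\]
So $\mu_i$ is not attained at such a slot $v$. Hence $\mu_i\le F_i$, which also settles this last case.
\end{claimproof}

\begin{proof}[Proof of Proposition~\ref{lem:lower}]
We run the algorithm in continuous time. Each edge of player 0 \emph{fires} at the times of an independent Poisson process of rate $1$, and it is switched if it is improving at that moment. The resulting sequence of moves is a run of Random-Edge. A fast edge fires at total rate $R$.

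By the usual tail bounds for Poisson and binomial variables, each of the following statements fails with probability $Q^{-\Omega(k)}$, conditioned on the past.
\begin{description}
\item[(T1)] At most $k$ given fast edges fire in a given order within time $\theta/4$.
\item[(T2)] A sum of $\ell$ consecutive waiting times of rate $R$ lies strictly between $\theta/2$ and $2\theta$.
\item[(T3)] A sum of at most $(Q+1)k$ consecutive waiting times of rate at least $1$ is at most $2Qk$.
\item[(T4)] Among $k$ given edges, fewer than $k/4$ do not fire in a given interval of length $\theta/4$.
\item[(T5)] A ring makes fewer than $k/8$ up-moves in a given interval of length $20\theta$.
\end{description}
For (T1)--(T3), the failure probability is $e^{-\Omega(Qk)}$ because $R\theta=\ell=Qk$. For (T4), it is at most $2^ke^{-\theta k/16}$. For (T5), Observation~\ref{obs:ring} bounds the number of up-moves by a Poisson variable of mean $O(Q^3\theta)=O(k/Q)$, which gives $(O(1/Q))^{k/8}$. We apply (T5) to consecutive intervals, so that \emph{every} interval of length $20\theta$ contains fewer than $k/4$ up-moves per ring.

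We show that the run passes through one \emph{epoch} for each configuration. An epoch has duration polynomial in $Q$ and uses polynomially many instances of (T1)--(T5). So for a small constant $\alpha>0$, all instances in the first $Q^{\alpha k}$ epochs hold with probability $1-Q^{-\Omega(k)}$. We assume this from now on.

The epoch of $(u_1,\dots,u_k)$ starts with the following properties, which $\sigma_0$ has for $(0,\dots,0)$.
\begin{description}
\item[(S1)] If $u_i\ge1$, then $\val(o_{i,\Gamma})-P_{i,u_i}\ge F_i$.
\item[(S2)] All nodes of chain $c=u_1\bmod2$ use their reset edges.
\item[(S3)] The hypothesis of Observation~\ref{obs:bound} holds. An active digit that was not active in the preceding epoch has no member with a positive slot.
\end{description}
The epoch ends with the first move after which the hypothesis of Observation~\ref{obs:bound} fails. All statements below refer to the time before this move, measured from the start of the epoch.

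\smallskip
\textit{The pointers.} By (T1), the edges from $f_i^{u_i}$ to $e_{i,u_i}$ fire in the order $i=k,\dots,1$ before time $\theta/4$. By (S1) and induction, each has value at least $F_i$ when it fires. Together with Observation~\ref{obs:bound}, we get $\val(f_i^{u_i})=F_i$ for all $i$ from time $\theta/4$ on.

\smallskip
\textit{The clock.} From time $\theta/4$ on, the reset edges of chain $1-c$ have value $F_1-H$, and its forward edges have smaller values. So all its nodes take their reset edges by time $\theta/2$ and keep them.

In chain $c$, a node $t^c_j$ with $j\ge2$ cannot leave its reset edge while $t^c_{j-1}$ uses its reset edge. By (S2) and (T2), no node with $j\ge\ell$ has moved at time $\theta/4$. From then on, consider the longest prefix $t^c_1,\dots,t^c_j$ of nodes that use forward edges. Its nodes never move again, and $\val(t^c_j)=F_1-j\lambda$. The forward edge of $t^c_{j+1}$ is improving. No later forward edge is improving, as it leads to a reset edge through edges of negative weight.

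Let $T_m$ be the time at which the prefix reaches $t^c_{m\ell}$. By (T2), we have $T_1\le9\theta/4$ and $\theta/2<T_{m+1}-T_m<2\theta$. From time $T_m$ on, the edge from $r^m$ to $t^c_{m\ell}$ has value
\[
\rho_m=F_1+K_m-m\ell\lambda ,
\]
and it fires before $T_m+\theta/4$. The edges from $r^0,r^1$ to nodes outside the prefix have values below $F_1$. Note that $\rho_1>F_1$ and $\rho_m\ge\rho_{m-1}+\gamma$. For $m\ge2$, we call the interval $[T_m+\theta/4,\,T_m+\theta/2]$ \emph{tick} $m$. Throughout this tick,
\begin{equation}\label{eq:tick}
\val(r^m)=\rho_m\qquad\text{and}\qquad\val(r^{m-1})=\rho_{m-1}.
\end{equation}
The time $T_{M/2+1}$ separates the \emph{first half} of the epoch from the \emph{second half}. It is at least $M\theta/4=Q^2k/4$.

\smallskip
\textit{The inactive rings.} Suppose $u_i=-1$. Then all lower digits are $-1$ as well, so $F_{i+1}=F_1$. From tick 2 on, the exits of slot $-1$ have value at least $F_1$. By Observation~\ref{obs:bound}, all other exits have value at most $B_{i,Q}+K_M+F_{i+1}-\omega_{i+1}<F_1$. Since $\lambda_{-1}$ is the smallest constant, the hubs of slot $-1$ are then strictly better than all other hubs of their group. By (T3), all members reach slot $-1$ before the second half, and they stay there.

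\smallskip
\textit{The critical ring.} We show that the epoch ends before $T_M$. Let $i=i^*$ and $u=u_i$. From tick 2 on,
\begin{equation}\label{eq:high}
\val(x_{(v,\varphi)})\ge B_{i,v}+F_i\qquad\text{for all }v>u.
\end{equation}
From tick $M/2+2$ on, both $r^0$ and $r^1$ have values above $F_i+K_{M/2}$. Then for each $v\le u$, player 1 prefers $z_{i,v}$ at both nodes $y_{(v,\varphi)}$, so the two exits of slot $v$ have a common value $X_v$. We have
\[
X_{-1}\le F_{i+1}-\omega_{i+1}+K_M,\qquad X_v=B_{i,v}+F_{i+1}-L_{i,v}+K_{M/2}\quad(0\le v\le u).
\]
Together with~\eqref{eq:high}, this shows that for $v\le u$ all exits of slots above $v$ have value at least $X_v+\gamma$.

Let $v\le u$ be the lowest slot in use, let $g$ be the first group that uses it, and let $b$ be the number of members of that group with slot $v$. By Observation~\ref{obs:ring}, all members have value at least $X_v-N\lambda$. Hubs of slots below $v$ have value less than $X_v-\gamma$, so no member moves there.

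Moreover $\val(o_0)\ge X_v+\gamma-N\lambda$, and the groups before $g$ only use slots above $v$. So in groups $1,\dots,g$, all hubs of slots above $v$ have value at least $X_v+\gamma-2N\lambda>X_v$. The hubs of slot $v$ have value below $X_v$. Thus no member of these groups enters slot $v$, and each of the $b$ members has an improving move to a higher slot.

Hence $(v,g,-b)$ never decreases lexicographically, and it increases at rate at least $1$. It takes at most $(Q+1)k$ values. By (T3), the epoch ends within time $2Qk$ after tick $M/2+2$, which is before $T_M$.

\smallskip
\textit{No ring runs ahead.} The \emph{limit} of an active digit $i$ is $u_i$, except that the critical digit has limit $u_i+1$ in the second half. The limit never decreases while a digit stays active, also from one epoch to the next. A member is \emph{ahead} if its slot exceeds the limit. We claim that fewer than $k/2$ members of an active digit are ever ahead.

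First, if $w$ is the limit during tick $m$, then $\val(z_{i,w})+D_w\ge\rho_m$. Indeed, for $i<i^*$ we have $\val(z_{i,w})=F_1$ and $D_w=K_M$. For $i=i^*$ in the first half, we have $\val(z_{i,w})=F_1$ and $m\le M/2$. In the remaining cases, $\val(z_{i,w})\ge F_1+\omega_1$. So the exit of the \emph{leading type} $(w,m\bmod2)$ has value $B_{i,w}+\rho_m$. By~\eqref{eq:tick}, every other exit of a slot at most $w$ is smaller by at least $\gamma$.

Now consider the first moment at which the claim fails, and the interval of length $20\theta$ before it, which may reach into the preceding epoch. The ring makes fewer than $k/4$ up-moves in this interval. If the run started or the digit became active in the interval, then no member was ahead at that time, and we have a contradiction.

Otherwise, the interval contains two consecutive ticks from one half of an epoch. To see this, note that a completed half lasts more than $20\theta$. For a second half this holds because more than $k/2$ members of the critical ring must make an up-move. So a subinterval of length $10\theta$ lies in a single half, and the bounds on the times $T_m$ give the two ticks. The limit $w$ is the same in both.

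At the start of the first tick, more than $k/2$ members are not ahead. One of them makes no up-move in the interval, so it keeps its type until it possibly drops to lower slots. The two ticks have different leading types. Hence, throughout one of the ticks, this member has a slot at most $w$ and a type that is not leading.

By Observation~\ref{obs:ring}, all nodes $o_g$ then have smaller values than the exit of the leading type. So in each group $g$, the hub of the leading type has value $\val(o_{g-1})-\lambda_w$. This is strictly more than the value of any hub of the group with a higher slot. Thus a member is not ahead just after its edge to this hub fires during the tick. By (T4), this edge fails to fire for fewer than $k/4$ members. Any other member needs an up-move to be ahead again. So fewer than $k/4+k/4$ members are ahead at the end of the interval, a contradiction. This proves the claim.

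\smallskip
\textit{The next epoch.} By the claim, the epoch ends in its second half, at the moment when all members of the critical ring $i=i^*$ have slots above $u=u_i$. By~\eqref{eq:high} and Observation~\ref{obs:ring},
\[
\val(o_{i,\Gamma})-P_{i,u+1}\ge B_{i,u+1}+F_i-N\lambda-P_{i,u+1}\ge F_i+L_{i,u}=F_{i+1}.
\]
This gives (S1) for digit $i$ in the next configuration. For higher digits (S1) persists, since values never decrease, and for lower digits it is vacuous. Chain $1-c$ has been reset, which gives (S2). Finally, (S3) follows from the claim and from the analysis of the inactive rings.

So the run passes through $Q^{\alpha k}$ epochs, each of which contains an iteration.
\end{proof}

\section{Concluding the proof}\label{sec:conclude}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $n_0\ge1$. There are at most $n^2$ improving moves, so Random-Edge is $(s,n^{-2})$-fair for every $s$. With $s=\lceil\sqrt{n_0}\,\rceil$, Proposition~\ref{prop:upper} bounds the expected number of iterations by
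\[
n\cdot n^{2\sqrt{n_0}+2}\cdot n^{5\sqrt{n_0}+4}=n^{7\sqrt{n_0}+7}.
\]

For the lower bound, fix $C\ge\max(12,1/\delta)$. Take the largest even $Q$ for which $\mathcal G_Q$ has at most $n$ nodes. Add nodes whose only edge leads to $\top$ until there are $n$ nodes. Then $k=\Theta(\sqrt n)$ and $Q=\Theta(n^{1/(2C)})$. The number of edges is $O(Qn)$, which is at most $n^{1+\delta}$ for large $n$. Proposition~\ref{lem:lower} gives $Q^{\Omega(k)}=n^{\Omega(\sqrt n)}$ iterations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noise}]
Switch-Half is $(s,2^{-s}/n)$-fair. So Proposition~\ref{prop:upper} gives the bound $s\,2^{s^2}n^{s+5n/s+4}$, and we take $s=\lceil(n\log n)^{1/3}\rceil$.

With noise of rate $\eta$, the strategies of player 0 form an $(s,\eta/n^2)$-fair run, whatever happens in the other iterations. We take $s=\lceil\sqrt n\,\rceil$. For the symmetric algorithms, the same argument applies to player 1 after exchanging the players and adding one to all priorities. The expected time until both strategies are optimal is at most the sum of the two bounds.
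\end{proof}

\section{Discussion}
We showed that Random-Edge takes $n^{\Theta(\sqrt n)}$ iterations in the worst case. A trap for a randomized rule has to be large, since otherwise the rule leaves it by chance. On the other hand, a run can only meet $n^{O(n/s)}$ truncated valuations at which all traps have size above $s$. The two effects balance at $s=\sqrt n$, and our example attains both. So the memoryless rule Random-Edge comes close to the bound $2^{O(\sqrt{n\log n})}$ of Random-Facet, but it does not reach it.

Theorem~\ref{thm:noise} gives a partial answer to the question of~\cite{DLM}. The strategies of the two players may interact in any way without an exponential worst case, provided that a few unfiltered random moves are mixed in. However, the guarantee comes from the noise. We do not show that the interaction itself helps.

The upper bound uses the lexicographic structure of parity games: after truncation, a single anchor node accounts for the valuation of a whole level set. We make no such claim for mean payoff or discounted games with arbitrary weights. We also leave open whether the exponent $2/3$ for Switch-Half can be lowered to $1/2$.

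\end{document}
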